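\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Tangent functions outside codimension four]{Singularities of Dir-minimizing functions: uniqueness of tangent functions outside codimension four and a frequency gap}
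\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Dir-minimizing $Q$-valued function of $m$ variables has a unique tangent function at every singular point outside a set of Hausdorff dimension at most $m-4$. We also prove that the degrees of homogeneous Dir-minimizers of three variables form a discrete set. This answers, for $m=3$, the frequency gap question of De Lellis, Minter and Skorobogatova. Both results follow from an inequality of Kurdyka--\L ojasiewicz type for $Q$-valued maps on the $2$-sphere, which needs no assumption on their branching.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\R^m$ be open and connected, and let $u:\Omega\to\A_Q(\R^n)$ be Dir-minimizing in the sense of Almgren \cite{Alm,DS}. Such maps are the linearization of area-minimizing currents at flat singular points. Near any point $p$, the map $u$ is a finite sum of Dir-minimizers, each having all its values equal at $p$, and the average of each summand is harmonic. The local study of all singular points therefore reduces to the case
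\begin{equation}\label{e:u}
\boldsymbol\eta\circ u\equiv0,\qquad u\not\equiv Q\llbracket0\rrbracket,\qquad p\in\Delta_Q:=\{u=Q\llbracket0\rrbracket\},
\end{equation}
where $\boldsymbol\eta$ denotes the average. At such a point the frequency
\[
I_{p,u}(r)=\frac{r\int_{B_r(p)}|Du|^2}{\int_{\partial B_r(p)}|u|^2}
\]
decreases to a limit $I_{p,u}(0)>0$ as $r\downarrow0$. The normalized rescalings of $u$ subconverge to homogeneous Dir-minimizers of this degree, called \emph{tangent functions}. Two basic questions are whether the tangent function depends on the subsequence, and which degrees can occur.

Let $\mathscr F(Q,n)$ be the set of positive degrees of nonzero homogeneous Dir-minimizers $\R^3\to\A_Q(\R^n)$.

\begin{theorem}\label{t:main}
Let $m\ge3$ and let $u$ be a Dir-minimizer as in \eqref{e:u}. There is a set $E\subset\Delta_Q$ of Hausdorff dimension at most $m-4$, empty if $m=3$, with the following property. For every $p\in\Delta_Q\setminus E$, the frequency $\alpha=I_{p,u}(0)$ belongs to $\mathscr F(Q,n)$, and $r^{-\alpha}u(p+r\,\cdot)$ converges locally uniformly, as $r\downarrow0$, to a nonzero homogeneous Dir-minimizer.
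\end{theorem}

In \cite[Section 1.1]{DMS}, De Lellis, Minter and Skorobogatova ask whether there is $\delta(m,n,Q)>0$ such that no homogeneous Dir-minimizer has degree in $(1,1+\delta)$. For $m=2$ all degrees are multiples of $1/Q!$, so the first nontrivial case is $m=3$. In that case we find a gap on both sides of every degree.

\begin{theorem}\label{t:gap}
For all $Q$ and $n$, every bounded subset of $\mathscr F(Q,n)$ is finite.
\end{theorem}

De Lellis and Skorobogatova \cite[Section 2]{DSk} attach a singularity degree $\mathrm I(T,p)\ge1$ to each flat singular point $p$ of an area-minimizing current $T$. They prove that every fine blow-up at $p$ is a nonzero Dir-minimizer, homogeneous of degree $\mathrm I(T,p)$. Theorem \ref{t:gap} thus has the following consequence, in the notation of \cite{DMS}.

\begin{corollary}
Let $T$ be a $3$-dimensional area-minimizing integral current in a $C^{3,\kappa_0}$ submanifold of $\R^{3+n}$. At flat singular points of density $Q$, the singularity degree takes values in the discrete set $\mathscr F(Q,n)$. In particular $\mathfrak F_{Q,<1+\delta}(T)=\mathfrak F_{Q,1}(T)$ for some $\delta=\delta(Q,n)>0$.
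\end{corollary}

We do not settle the gap question for $m\ge4$, and our $\delta$ is not effective. Theorem \ref{t:main} belongs to the linear theory: we do not prove its analogue for tangent cones of currents.

\subsection{Comparison with earlier work}
For $m=2$, tangent functions are unique and singular points are isolated \cite{DS}. In higher dimensions, Krummel and Wickramasekera \cite{KW} proved uniqueness at $\mathcal H^{m-2}$-a.e.\ branch point. This is the linear counterpart of the uniqueness theorem in \cite{DMS}; see also \cite{DMSV} for rectifiability. Those uniqueness arguments descend from Simon's work \cite{S93} and concern blow-ups that depend on two variables, which are explicit. Theorem \ref{t:main} must also treat blow-ups that depend on three variables. These are not classified, their singularities are not isolated, and they may have multiple sheets which split and branch at nearby scales.

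The use of \L ojasiewicz's inequality for uniqueness is due to Simon \cite{S83}, who applied it to slices transversal to a spine in \cite{S95}. Competitors built from descending paths on the sphere appear in \cite{ESV,CSV}. For $Q=2$, Taubes and Wu \cite{TW} study eigenvalues on the sphere as functions of the branch points, and \cite{CH,HHS} prove rigidity of certain critical configurations. Gradient inequalities and finiteness of critical values near some bubble trees are obtained in \cite{MRS,Ru,BT}. We also borrow Ekeland's variational argument \cite{Ek}, the tree coordinates of Fulton and MacPherson \cite{FM}, and Almgren's device of merging nearby sheets. The sorting of sheets by their mutual distances is in the spirit of the layer subdivision of \cite{DMS}.

\section{Preliminaries and notation}

\subsection{Notation}
We follow \cite{DS}, write $\A_q=\A_q(\R^n)$, and assume $Q\ge2$. For a $q$-valued map $b$ we set $b^\circ=\sum_i\llbracket b_i-\boldsymbol\eta\circ b\rrbracket$. Then
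\begin{equation}\label{e:split}
|b|^2=q|\boldsymbol\eta\circ b|^2+|b^\circ|^2,\qquad|Db|^2=q|D(\boldsymbol\eta\circ b)|^2+|Db^\circ|^2 .
\end{equation}
Let $\boldsymbol\xi$ and $\boldsymbol\rho$ be Almgren's embedding and retraction \cite[Theorem 2.1]{DS}. For average-free $w,w'$ and $t\in[0,1]$ put
\[
[w,w']_t:=\big(\boldsymbol\xi^{-1}\boldsymbol\rho((1-t)\boldsymbol\xi(w)+t\boldsymbol\xi(w'))\big)^\circ .
\]
The $t$-derivative of this interpolation is bounded by $C\G(w,w')$, and its spatial derivative by $C(|Dw|+|Dw'|)$.

Let $\Sp$ be the unit sphere of $\R^3$ and $\|\cdot\|$ the norm of $L^2(\Sp)$. Let $\mathscr W$ be the set of average-free maps in $W^{1,2}(\Sp,\A_Q)$. We fix $\alpha>0$ and $\mu\ge1$, and set
\[
\lambda=\alpha(\alpha+1),\qquad F(g)=\int_\Sp|Dg|^2-\lambda|g|^2 .
\]
We write $F_U$ for the same integral over a set $U$. Constants may depend on $m,n,Q,\alpha,\mu$.

\subsection{Main descent theorem}

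\begin{definition}
A \emph{path} of duration $\tau$ is an average-free $\gamma\in W^{1,2}((0,\tau)\times\Sp,\A_Q)$ whose traces $\gamma(0)$ and $\gamma(\tau)$ lie in $\mathscr W$. We set
\[
\drop(\gamma)=F(\gamma(0))-F(\gamma(\tau)),\qquad\cost(\gamma)=\int_0^\tau\|\partial_t\gamma\|^2+\big(F(\gamma(t))-F(\gamma(0))\big)_+\,dt .
\]
\end{definition}

The cost is subadditive when paths of nonnegative drop are concatenated.

\begin{definition}
A \emph{gauge} is a convex function $\Psi$ on $[0,\infty)$ such that $\Psi(0)=0$, $0<\Psi(s)\le s$ for $s>0$, $\Psi(s)/s^2$ is nonincreasing, and $\int_0^1\Psi^{-1/2}<\infty$.
\end{definition}

A gauge is increasing, and it satisfies $\Psi(Cs)\le C^2\Psi(s)$ for $C\ge1$. Moreover $s^2=o(\Psi(s))$ as $s\downarrow0$.

\begin{theorem}[Descent Theorem]\label{t:descent}
There is a gauge $\Psi$, depending only on $Q,n,\alpha,\mu$, with the following property. From every $g\in\mathscr W$ with $\|g\|\le1$ there starts a path $\gamma$ of duration at most $3$ with
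\[
\drop(\gamma)\ge\mu\cost(\gamma)\qquad\text{and}\qquad\drop(\gamma)\ge\Psi(|F(g)|).
\]
\end{theorem}

\subsection{Structure of the paper}
In Part 1 we show that a map with no efficient descending path can be deformed cheaply to one with boundedly many branch points. In Part 2 we describe the energy of such maps in an o-minimal structure, up to and including collisions of the branch points, and deduce Theorem \ref{t:descent}. In Part 3 we apply that theorem to spherical slices of a minimizer. Two combinatorial lemmas are proved in the appendix.

\part{Bounded Branching}

\section{Main statement and first estimates}

\begin{definition}
A map $g\in\mathscr W$ is \emph{$\eps$-stalled} if every path $\gamma$ from $g$ of duration $\tau\le1$ satisfies $\drop(\gamma)\le\mu(\cost(\gamma)+\tau\eps)$.

We denote by $\mathscr B(B,K)$ the set of $g\in\mathscr W$ with $|g|\le K$ that lift to a single-valued $W^{1,2}$ function on a $Q$-sheeted covering, possibly disconnected, of $\Sp$ minus $B$ points.
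\end{definition}

\begin{assumption}\label{a:stalled}
$0<\eps\le1$, and $g$ is $\eps$-stalled with $\|g\|\le2$ and $|F(g)|\le1$.
\end{assumption}

\begin{theorem}\label{t:branch}
There are $B$ and $K$ such that every $g$ as in Assumption \ref{a:stalled} is joined to a map in $\mathscr B(B,K)$ by a path $\gamma$ of duration $\frac12$ with $\cost(\gamma)+|\drop(\gamma)|\le K\eps$.
\end{theorem}

The difficulty is that a few sheets of $g$ may lie extremely close together. Their mutual branching is then invisible to the frequency of $g$, so such groups must be studied separately.

\begin{definition}
Let $U\subset\Sp$ be open and connected. A \emph{block} of size $q$ over $U$ is a continuous map $b:\tilde U\to\A_q$, on a connected finite covering $\tilde U$ of $U$, with the following property. For each $x\in U$, $g(x)$ is the sum of the $b(\tilde x)$, with $\tilde x$ above $x$, and of a remainder, and all these summands have pairwise disjoint supports. The \emph{shape} of the block is $w=b^\circ$. Its \emph{gap} at $\tilde x$ is the distance from the values of $b(\tilde x)$ to the other values of $g(x)$. We regard $g$ itself as a block with infinite gap.
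\end{definition}

By \eqref{e:split}, we may replace the shape $w$ by another average-free map $w'$, keeping $\boldsymbol\eta\circ b$ and the remainder. This changes $F(g)$ by $F_{\tilde U}(w')-F_{\tilde U}(w)$.

\begin{lemma}\label{l:basic}
Let $w$ be the shape of a block. If $w'$ is average-free and equals $w$ outside a compact set $\mathsf K$, then for $0<\tau\le1$
\begin{equation}\label{e:am}
F_{\mathsf K}(w)-F_{\mathsf K}(w')\le\frac C\tau\int_{\mathsf K}\G(w,w')^2+C\tau\int_{\mathsf K}\big(|Dw|^2+|Dw'|^2+|w|^2\big)+C\tau\eps .
\end{equation}
If $w_\sigma=(1+\sigma\varphi)w$ or $w_\sigma=w\circ\exp(\sigma X)$, with $\varphi$ and $X$ smooth and compactly supported, then at $\sigma=0$
\begin{equation}\label{e:st}
|\partial_\sigma F_{\tilde U}(w_\sigma)|\le C\sqrt\eps\,\|\partial_\sigma w_\sigma\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{e:am} use the path $[w,w']_{t/\tau}$. For \eqref{e:st} use the path $w_{\sigma t/\tau}$ with $\tau=|\sigma|\,\|\partial_\sigma w_\sigma|_{\sigma=0}\|_{L^2}/\sqrt\eps$, and let $\sigma\to0$ from either side.
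\end{proof}

\begin{lemma}\label{l:holder}
There are $r_0>0$ and $\kappa\in(0,\frac12)$ such that $\|g\|_{C^{0,\kappa}}\le C$ and the following holds. If $w$ is the shape of a block over a disc $B_r$ with $r\le r_0$, then on $B_{3r/4}$
\[
\|Dw\|_{L^2}+\sup|w|+r^\kappa[w]_\kappa\le Ch,\qquad h:=\sup_{B_r\setminus B_{r/2}}|w|+\sqrt{r\eps}.
\]
\end{lemma}

\begin{proof}
In \eqref{e:am} take $\mathsf K$ to be a disc $\overline B_\rho$ and $\tau=\rho$, and apply Poincar\'e's inequality to $\G(w,w')$. For $\rho\le r_0$ we get
\[
\int_{B_\rho}|Dw|^2\le2\int_{B_\rho}|Dw'|^2+C\int_{B_\rho}|w|^2+C\rho\eps .
\]
First take $w'=(1-\chi)w$, with cutoffs $\chi$ equal to $1$ on $B_{r/2}$. Since $\int_{B_\rho}|w|^2\le Cr^2(\int_{B_\rho}|Dw|^2+h^2)$ for $\rho\ge\frac34r$, hole filling gives $\int_{B_{7r/8}}|Dw|^2\le Ch^2$. By Sobolev's inequality, $\int_{B_\rho(x)}|w|^2\le C\rho\|w\|_{L^4}^2\le C(\rho/r)h^2$ for all discs $B_\rho(x)\subset B_{7r/8}$.

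Next let $\mathcal E(\rho)=\int_{B_\rho(x)}|Dw|^2$, and let $w'$ be a Dir-minimizing extension of $w|_{\partial B_\rho(x)}$. By \cite[Proposition 3.10]{DS} its energy is at most $C\rho\mathcal E'(\rho)$. Hence $\mathcal E\le C\rho\mathcal E'+C(\rho/r)h^2$, so $\mathcal E(\rho)\le C(\rho/r)^{2\kappa}h^2$. Morrey's lemma gives the remaining estimates. This last argument applies to $g$ without any prior continuity, because $g$ is bounded in $W^{1,2}$.
\end{proof}

\section{Limits of blocks}

We prove Theorem \ref{t:branch} by contradiction. For the rest of Part 1, let $g_k$ and $\eps_k$ satisfy Assumption \ref{a:stalled} but violate the conclusion with $B=K=k$. Fix $0<\beta<\min\{\kappa,1/Q!\}$ and set
\[
\eta_k=k^{1/4}\sqrt{\eps_k}.
\]
At scale $r$ we will ignore separations smaller than $\eta_kr^\beta$. This threshold is much larger than the error $\sqrt{r\eps_k}$ in Lemma \ref{l:holder}.

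To avoid repeated passage to subsequences, we fix a nonprincipal ultrafilter on $\mathbb N$. Limits, the relation $\ll$, boundedness, and the words ``for most $k$'' all refer to it. The index $k$ is usually omitted. A bound that holds along every sequence of choices holds uniformly for most $k$, since otherwise we could make a nearly worst choice for each $k$.

\begin{lemma}[Compactness]\label{l:compact}
Let either $r_k\equiv1$, or $r_k\to0$. In the second case dilate a stereographic coordinate by $1/r_k$. Let $Y$ be a connected finite covering of a domain in $\Sp$, respectively in $\mathbb C$. Suppose that $w_k$ are shapes of blocks, defined on each compact subset of $Y$ for most $k$. Suppose also that $h_k\gg\sqrt{r_k\eps_k}$ and that $w_k/h_k$ is locally bounded.

Then $w_k/h_k$ converges locally uniformly and in $W^{1,2}_{\rm loc}$ to a map $w$. If $r_k\to0$, then $w$ is Dir-minimizing on compact subsets of $Y$. If $r_k\equiv1$, then $w$ is stationary for $F$ under the variations of Lemma \ref{l:basic}.
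\end{lemma}

\begin{proof}
Lemma \ref{l:holder} gives uniform and weak convergence. Let $w'$ be average-free and equal to $w$ outside a compact set. Choose a cutoff $\chi$ equal to $1$ on that set, such that the layer $\{0<\chi<1\}$ carries arbitrarily little of the limiting energy measure. Apply \eqref{e:am} to the competitor $[w_k,h_kw']_\chi$ and divide by $h_k^2$.

If $r_k\to0$ we take $\tau=r_k$. If $r_k\equiv1$ we take $w'=w$ and let $\tau\to0$ slowly. In both cases the right side tends to $0$. The choice $w'=w$ gives strong convergence. General $w'$ give minimality when $r_k\to0$. When $r_k\equiv1$, stationarity follows from \eqref{e:st}.
\end{proof}

We write $e^{s+i\theta}$ for a stereographic coordinate centered at a given point. In these coordinates the integrand of $F$ is $|w_s|^2+|w_\theta|^2-\omega|w|^2$, with $\omega=\lambda\cosh^{-2}s$. For flat limits we set $\omega=0$. For a limit $w$ on a covering of an annulus put
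\[
H=\int|w|^2d\theta,\qquad N=\frac{H'}{2H},\qquad P=\int|w_s|^2-|w_\theta|^2+\omega|w|^2\,d\theta .
\]
The outer and inner variations give $H'=2\int w\cdot w_s$ and
\begin{equation}\label{e:freq}
H''=4\int|w_s|^2-2P\ge-2\omega H,\qquad P'=\omega'H,\qquad N'=\frac2H\int|w_s-Nw|^2-\frac PH .
\end{equation}

\begin{lemma}[Unique continuation]\label{l:ucp}
Let $w$ be as in Lemma \ref{l:compact}. Suppose that $w$ vanishes on an open set, or tends to zero faster than every power at a puncture of $Y$. (In the flat case the puncture may be $\infty$.) Then $w\equiv0$.
\end{lemma}

\begin{proof}
Put the puncture at $s=-\infty$. The energy also decays, by the outer variation, so $P(s)=\int_{-\infty}^s\omega'H$. Let $\zeta''=-2\omega\zeta$ with $\zeta(-\infty)=1$, and choose $s_0=s_0(\lambda)<0$ so that $\frac12\le\zeta\le1$ on $(-\infty,s_0]$. On this interval $H/\zeta$ is nondecreasing. Hence $P\le2\omega H$, and $N'\ge-2\omega$ wherever $H>0$.

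If $H(s_1)>0$ for some $s_1\le s_0$, then $N$ is bounded above to the left of $s_1$. This gives $H(s)\ge ce^{Cs}$, a contradiction. So $w=0$ near the puncture. Centering the same argument at interior points of $\{w=0\}$ shows that the interior of this set is closed in $Y$.
\end{proof}

Set $\Sigma=\frac1{Q!}\mathbb Z\cup\{\beta\}$. A \emph{profile} is a pair $(w,a)\ne(0,0)$, where $a\ge0$ and $w$ is an average-free $q$-valued map on $\R\times(\R/2\pi j\mathbb Z)$, with $jq\le Q$, which is Dir-minimizing on compact sets. A profile is \emph{pure of slope $\nu$} in each of the following cases:
\begin{itemize}
\item $\nu=\beta$ and $w=0$;
\item $\nu\in\frac1{Q!}\mathbb Z\setminus\{0\}$, $a=0$, $w$ has no singular points, and its sheets have the form $e^{\nu s}\varphi(\theta)$;
\item $\nu=0$, $a=0$, $w$ has no singular points, and its sheets are affine functions of $s$.
\end{itemize}
In the last two cases, the distance between two distinct sheets lies between $ce^{\nu s}$ and $C(1+|s|)e^{\nu s}$.

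\begin{lemma}[Liouville property]\label{l:liouville}
There is $\delta_0>0$, less than a quarter of the distance between any two points of $\Sigma$, with the following property. Let $\nu_1\le\nu_2$, and let $(w,a)$ be a profile with
\[
|w|+ae^{\beta s}\le C\max\{e^{\nu_1s},e^{\nu_2s}\}.
\]
Then $[\nu_1,\nu_2]$ meets $\Sigma$. If $[\nu_1,\nu_2]\subset[\nu-\delta_0,\nu+\delta_0]$ with $\nu\in\Sigma$, then the profile is pure of slope $\nu$.
\end{lemma}

\begin{proof}
If $a>0$ then $\beta\in[\nu_1,\nu_2]$. It therefore suffices to study $w\ne0$. Note that $P$ is constant, and that the singular points of $w$ are isolated \cite[Theorem 0.12]{DS}.

Suppose $\nu_1>0$; the case $\nu_2<0$ is symmetric. Then $P=0$, so $N$ is nondecreasing, with values in $[\nu_1,\nu_2]$. If $N$ is a constant $\nu$, then $w_s=\nu w$. The singular set is then invariant under translation in $s$, hence empty. The sheets satisfy $\varphi''=-\nu^2\varphi$ and close up after at most $Q$ turns, so $\nu\in\frac1{Q!}\mathbb Z$. In general, apply this to the limits of the normalized translates of $w$. It shows that $N(\pm\infty)\in\frac1{Q!}\mathbb Z$, and both assertions follow.

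It remains to treat $|w|\le Ce^{\delta_0|s|}$. Let $\Theta(s)=\int|w_\theta|^2d\theta$, so that $\int|w_s|^2d\theta=P+\Theta$. Let $\mathcal Y(b)=\int_{-b}^b\Theta$. For $b\ge10$ choose $\theta_0$ with
\[
2\pi j\,\G(w(-b,\theta_0),w(b,\theta_0))^2\le2b\int_{-b}^b(P+\Theta).
\]
We build a competitor on $[-b,b]$. In layers of width $\ell\le1$ at the two ends, interpolate from $w(\pm b,\cdot)$ to the constants $w(\pm b,\theta_0)$. Between the layers use a geodesic of $\A_q$. Minimality gives
\[
\mathcal Y(b)\le C\ell^{-1}\mathcal Y'(b)+C\ell|P|,
\]
with $C$ depending only on $Q$ and $n$. Take $\ell=1$. Then $\mathcal Y$ is bounded, or else it grows at least like $e^{b/C}$. For small $\delta_0$, Caccioppoli's inequality excludes the second alternative. Now let $b\to\infty$ along a sequence with $\mathcal Y'(b)\to0$, and then let $\ell\to0$. We get $\Theta\equiv0$. The singular set is invariant under rotation, hence empty, and the sheets are affine.
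\end{proof}

For a block over an annulus we define its \emph{amplitude} by
\[
h(s)=\eta e^{\beta s}+\sup\{|w(s',\theta)|:|s'-s|\le1\}.
\]

\begin{lemma}[Maximum principle]\label{l:max}
For each $\nu\notin\Sigma$ there is $\ell$ such that the following holds for most $k$. If the amplitude of a block is defined on $[s_1,s_2]\subset(-\infty,0]$, then every maximum point of $e^{-\nu s}h(s)$ on this interval lies within $\ell$ of an endpoint.
\end{lemma}

\begin{proof}
Otherwise there are maximum points $s_k$ whose distances from both endpoints diverge. In particular $s_k\to-\infty$. Translate by $s_k$ and divide by $h(s_k)$. Lemma \ref{l:compact} yields a profile with $|w|+ae^{\beta s}\le Ce^{\nu s}$, where $a=\lim\eta e^{\beta s_k}/h(s_k)$. This contradicts Lemma \ref{l:liouville}.
\end{proof}

\section{Induction on the size of a block}

A \emph{place} is a sequence of circles $\{s=s_k\}$, with centers $z_k\in\Sp$ and $s_k\to-\infty$. Two places with the same centers are \emph{distinct} if $|s_k-s_k'|\to\infty$.

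A \emph{cluster} at a place is a sequence of blocks such that, for each fixed $\ell$, they are defined over $\{|s-s_k|\le\ell\}$ and satisfy $|w|+\eta e^{\beta s}\ll\gap$ uniformly there. A cluster is \emph{tame} if $h(s_k+\cdot)/h(s_k)$ is locally bounded. In that case it has a limiting profile, as in the last proof. We call a cluster \emph{pure} if it is tame and its profile is pure. A place is \emph{$q$-regular} if all its clusters of size at least $q$ are pure.

A pure cluster of slope $\beta$ satisfies $|w|\ll\eta e^{\beta s}$, and we call it \emph{negligible}. Every other pure cluster splits into smaller clusters, its \emph{children}, according to the distinct sheets of its profile. Distances between children are comparable to the amplitude of the parent, and are much larger than $\eta e^{\beta s}$. Starting from $g$, we thus obtain at each $q$-regular place a tree of clusters whose leaves are negligible or of size less than $q$.

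Finally, a disc $B_r(x)$ is \emph{$q$-steady} if the following holds. For every continuous labeling $g_1,\dots,g_Q$ of the values of $g$ along a curve in the disc, and every set $J$ of at least $q$ indices, the quantity
\[
\diam\{g_i:i\in J\}+\eta r^\beta
\]
varies along the curve by a factor of at most $2$.

\begin{proposition}\label{p:induction}
The following hold for $2\le q\le Q$.
\begin{itemize}
\item[$(T_q)$] Every cluster of size at least $q$ is tame.
\item[$(R_q)$] There is $M$ such that, for any centers, at most $M$ distinct places fail to be $q$-regular.
\item[$(S_q)$] There are $c>0$ and nonempty sets $S=S_k\subset\Sp$ of bounded cardinality such that, with $d=\dist(\cdot,S)$, every disc $B_r(x)$ with $r\le c\,d(x)$ is $q$-steady.
\end{itemize}
\end{proposition}

The three statements are vacuous for $q=Q+1$. We assume them for $q+1$ and prove them for $q$, in order.

\subsection{Proof of $(T_q)$}
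Let $S$ be given by $(S_{q+1})$. That statement remains true if boundedly many points are added to $S$.

\medskip
{\bf Step 1: Continuation.} We claim that there are $\delta_1,c_1>0$ with the following property. Suppose that $q$ of the values of $g(x)$ have shape $w$ and gap $\Gamma$, with
\begin{equation}\label{e:isolated}
|w|+\eta d^\beta\le\delta_1\Gamma .
\end{equation}
Then these values continue to a block over $B_{c_1d(x)}(x)$, whose shape is bounded by $\Gamma$ and whose gap lies in $[\Gamma/2,2\Gamma]$.

There is nothing to prove if $q=Q$. Otherwise choose $\Gamma'\in[10\Gamma,C\Gamma]$ so that no value of $g(x)$ lies at a distance between $\Gamma'$ and $100\Gamma'$ from the given ones. The values within distance $\Gamma'$ form a group of at least $q+1$. Apply steadiness to this group, and to this group with one further value adjoined. Along every curve in $B_{cd(x)}(x)$ starting at $x$, the group keeps diameter at most $7\Gamma'$ and gap at least $40\Gamma'$. It therefore defines a block over that disc. Lemma \ref{l:holder}, applied to this block, proves the claim.

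Call a sequence of blocks of size $q$ \emph{hidden} on a set if $|w|+\eta d^\beta\ll\gap$ uniformly there. Suppose that it is hidden on a disc of radius comparable to $d$. Then its continuation along any curve of bounded length in the metric $|dx|/d$ exists and is hidden. To see this, divide $w$ by the gap, and apply the claim and Lemmas \ref{l:compact} and \ref{l:ucp} finitely many times.

\medskip
{\bf Step 2: Wild blocks.} We use the bubble tree of $S$. One vertex is $\Sp$ at scale $1$. The others are the dilations about a point of $S$ by $1/r_k$, where $r_k\to0$ is its distance to another point of $S$. Up to bounded changes of center and scale, there are finitely many vertices. Each has a limit domain, namely $\Sp$ or $\mathbb C$ with the limit points of $S$ removed. Each end of this domain continues into a \emph{neck}. This is an annulus of diverging modulus, centered at a point of $S$, on which $d$ is comparable to $e^s$. A neck either leads to another vertex or is a punctured disc.

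By Step 1, a block that is hidden on a disc of a limit domain is hidden on all compact subsets of a connected finite covering $Y$ of that domain. Each vertex carries at most $Q$ such blocks. Let $\mathsf K_j\subset Y$ be obtained by cutting all ends at logarithmic depth $j$, and set
\[
m_j=\sup_{\mathsf K_j}\big(|w|+\eta d^\beta\big).
\]
Call the block \emph{wild} if $m_j\ll m_{j+1}$ for all large $j$. If the block is not wild, then by Lemmas \ref{l:compact} and \ref{l:ucp} the suprema of $|w|+\eta d^\beta$ over any two compact sets with nonempty interior are comparable.

Now let a cluster of size $q$ be given. Add to $S$ the center of its place and one point of the circle. The cluster becomes a hidden block at a vertex. If this block is not wild, then the cluster is tame, since Lemma \ref{l:holder} controls $w$ near the punctures other than the center. It therefore suffices to exclude wild blocks.

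For wild blocks write $A\prec A'$ if there is $j'$ such that $m_j(A)\ll m_{j'}(A')$ for all $j$. This is a strict partial order on a finite set. We show that it has no maximal element, so that the set is empty.

\medskip
{\bf Step 3: Following the growth.} Let $A$ be wild. Choose an end in which $m_j$ is attained for infinitely many $j$. Let $\sigma=\pm s+\mathrm{const}$ measure depth along the corresponding neck, starting from a fixed circle in that end. Continue $A$ over $\{\sigma\le\sigma^*+1\}$, stopping when equality first occurs in \eqref{e:isolated}, or when we reach a fixed circle of the next vertex. Since $A$ is hidden, $\sigma^*\to\infty$. Let $m=\max_{[0,\sigma^*]}h$.

Let $\nu>0$ with $\pm\nu\notin\Sigma$. By wildness, the maximum of $e^{-\nu\sigma}h$ on $[0,\sigma^*]$ is not attained at bounded distance from $0$. Lemma \ref{l:max} then gives
\begin{equation}\label{e:super}
h(\sigma)\le C_\nu\,e^{-\nu(\sigma^*-\sigma)}\,m\qquad\text{on }[0,\sigma^*].
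\end{equation}
In particular the continuation does stop. Otherwise $\sigma^*$ could be chosen arbitrarily large for each $k$, whereas $h(0)>0$ and $h$ is bounded for fixed $k$.

Center at $\sigma^*$ and divide by $m$. By \eqref{e:super} and Lemma \ref{l:ucp}, the limit of $w/m$ vanishes. So does the limit of $\eta e^{\beta s}/m$, again by \eqref{e:super}. Thus $|w|+\eta d^\beta\ll m$ near the circle $\sigma=\sigma^*-2$.

By \eqref{e:super}, the value $m$ is attained at bounded distance from $\sigma^*$. By \eqref{e:isolated} and the claim in Step 1, the gap near $\sigma^*-2$ is therefore at least $cm$. So the block is hidden there. By Step 1 it stays hidden on every bounded neighborhood of $\sigma^*$, and equality in \eqref{e:isolated} cannot have occurred. We have thus reached a hidden block $A'$ at the next vertex. Its amplitudes on two compact sets are not comparable, so $A'$ is wild. Finally $m_j(A)\ll m$ for every $j$, so $A\prec A'$. \qed

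\subsection{Proof of $(R_q)$}
By $(T_q)$ there are a small $\delta_2>0$ and a constant $C$ such that the following holds for most $k$. If $s'\le-C$ and a block of size $q$ satisfies
\begin{equation}\label{e:isolated2}
|w|+\eta e^{\beta s}\le\delta_2\gap
\end{equation}
for $|s-s'|\le C$, then $h(s)\le Ch(s')$ for $|s-s'|\le1$.

Let $s^1<\dots<s^M$ be distinct places with the same centers that are not $q$-regular. By $(R_{q+1})$ it suffices to bound $M$ when every place in $[s^1,s^M]$ is $(q+1)$-regular. At each $s^i$ there is then a cluster $A$ of size $q$ that is not pure. Continue it over the largest interval $[s_L,s_R]\subset[s^1,s^M]$ on which \eqref{e:isolated2} holds.

\medskip
{\bf Step 1: $s_L=s^1$ or $s_R=s^M$.} Suppose not. Then $q<Q$, and equality occurs in \eqref{e:isolated2} on both boundary circles. Let $\Gamma(s)$ be the minimum of the gap of $A$ on the circle $s$.

At any place in $[s_L,s_R]$, consider the smallest cluster of the tree that strictly contains $A$. It is pure, and by \eqref{e:isolated2} it is not negligible. Either $A$ is one of its children, or $A$ meets several children; in the latter case \eqref{e:isolated2} forces $A$ to be a union of children. In both cases, the normalized limit of $\Gamma$ at this place is a minimum of distances between sheets of a pure profile.

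Let $\nu_L$ and $\nu_R$ be the slopes of these profiles at $s_L$ and $s_R$. We claim that $\nu_L\ge\nu_R$. If not, pick $\nu\in(\nu_L,\nu_R)\setminus\Sigma$. The minimum of $e^{-\nu s}\Gamma$ over $[s_L,s_R]$ is attained at diverging distance from both ends. At that place, the normalized limit of $e^{-\nu s}\Gamma$ has a positive global minimum. This is impossible for a pure profile, whose slope differs from $\nu$.

At $s_L$ and at $s_R$, equality in \eqref{e:isolated2} shows that $A$ contains at least two distinct sheets of the pure profile. Hence $A$ extends any bounded distance beyond $[s_L,s_R]$, and $h$ has exponential rates $\nu_L$ and $\nu_R$ near the two ends. Apply Lemma \ref{l:max} with exponent $\nu_R+\delta_0$ on $[s^i,s_R+\ell']$, where $\ell'$ is large and fixed. The maximum is not near the right endpoint, so it is near $s^i$. Argue in the same way on the left, with exponent $\nu_L-\delta_0$. Since $\nu_L\ge\nu_R$, the profile of $A$ at $s^i$ is bounded by $Ce^{\nu_Rs+\delta_0|s|}$. By Lemma \ref{l:liouville} it is pure, a contradiction.

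\medskip
{\bf Step 2: Counting.} At most $Q$ blocks of size $q$ satisfy \eqref{e:isolated2} on a given circle. By Step 1, our clusters therefore belong to at most $2Q$ maximal blocks. Fix one of these and shorten its interval by a constant. On the shortened interval, $\log h$ changes by at most a constant $C_0$ over each unit step.

Let $\nu'$ be one of the finitely many numbers $\nu\pm\delta_0$ with $\nu\in\Sigma$ and $|\nu|\le C_0+2$. Choose a minimum point of $f=e^{-\nu's}h$. By Lemma \ref{l:max}, $f(s)\le Cf(s')$ whenever $s$ lies between that minimum point and $s'$.

Consider a place distinct from all these minimum points and from the endpoints. Near it, each $f$ is monotone up to a constant factor: increasing for the smallest $\nu'$, and decreasing for the largest. So the profile satisfies the bound of Lemma \ref{l:liouville} for two consecutive values of $\nu'$. The interval between these values meets $\Sigma$, so it has the form $[\nu-\delta_0,\nu+\delta_0]$, and the profile is pure. This bounds $M$. \qed

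\subsection{Proof of $(S_q)$}
For fixed $k$, all sufficiently small discs are $q$-steady, because $\kappa>\beta$. Let $\Lambda\ge1$. Among the discs of radius at most $r_0$ that are not $q$-steady, choose successively one of nearly least radius whose $\Lambda$-fold enlargement is disjoint from those of the previous choices. Let $S$ be the set of chosen centers. Then every non-steady disc $B_r(x)$ with $r\le r_0$ satisfies $\dist(x,S)\le3\Lambda r$. If $\#S$ is bounded for some fixed $\Lambda$, we are done.

Otherwise there are $\Lambda_k\to\infty$ with $\#S_k\to\infty$. Lemma \ref{l:chain} gives arbitrarily many distinct places with common centers, each passing through the center of a chosen disc. By disjointness, the radius of this disc satisfies $r\ll e^s$. By $(R_q)$, one of these places is $q$-regular.

Take a curve in the corresponding disc and a set $J$ of at least $q$ indices. Consider the smallest cluster of the tree containing these values. If it is not negligible, then $J$ meets two children. The diameter is then comparable to the amplitude $h$ of the cluster, and varies by $o(h)$. If the cluster is negligible, then by Lemma \ref{l:holder} the diameter varies by at most
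\[
o(\eta e^{\beta s})(re^{-s})^\kappa=o(\eta r^\beta).
\]
So the disc is $q$-steady, a contradiction. \qed

\section{Proof of Theorem \ref{t:branch}}

Let $S$ and $c$ be given by $(S_2)$, with $c$ small. Let $r=c\,d(x)$ and $L_0\ge1$. There is $L\in[L_0,CL_0]$ such that no distance between two values of $g(x)$ lies in $[L\eta r^\beta,100L\eta r^\beta]$. By steadiness,
\begin{equation}\label{e:blocks}
\text{over $B_r(x)$, $g$ is a sum of blocks of diameter $\le3L\eta r^\beta$ and gap $\ge49L\eta r^\beta$.}
\end{equation}
Set $\vartheta=C_1\eta d^\beta$, where $C_1$ is so large that for $L_0=1$ these diameters are less than $\vartheta$ throughout $B_r(x)$.

\medskip
{\bf Step 1: Merging nearby sheets.} For $\sigma>0$, join two indices if $|g_i-g_j|\le\sigma\vartheta$. Let $\bar g_i^\sigma$ be the mean of the values in the connected component of $i$. Define
\[
\tilde g_i=\int_1^2\bar g_i^\sigma\,d\sigma,\qquad\gamma(t)=\sum_i\llbracket g_i+2t(\tilde g_i-g_i)\rrbracket\quad(0\le t\le\tfrac12).
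\]
The map $\tilde g$ is bounded, since $g$ is. We have $|\tilde g_i-g_i|\le C\vartheta$, and these displacements sum to zero over each component at level $\sigma=3$.

Within such a component, the displacements are $C$-Lipschitz functions of $\vartheta$ and of the differences $g_i-g_j$. Indeed, a perturbation of size $\delta$ changes the graph only for a set of $\sigma$ of measure $C\delta/\vartheta$. Applying \eqref{e:split} to each component, we obtain
\[
\|\partial_t\gamma\|^2+|F(\gamma(t))-F(g)|\le C\int_\Sp\Big(\vartheta^2+|D\vartheta|^2+\sum_{|g_i-g_j|\le3Q\vartheta}|Dg_i-Dg_j|^2\Big).
\]
Use \eqref{e:blocks} with $L_0$ so large that every pair in the last sum lies in a single block. By Lemma \ref{l:holder}, the integral over $B_{r/2}(x)$ is at most $C\eta^2r^{2\beta}$. A Whitney covering of $\Sp\setminus S$ has boundedly many discs of each dyadic size. Summing, we get
\[
\cost(\gamma)+|\drop(\gamma)|\le C\eta^2=C\sqrt k\,\eps_k .
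\]

\medskip
{\bf Step 2: Lifting.} At a $2$-regular place in a neck, each distance $|g_i-g_j|$ is either $\ll\vartheta$ or $\gg\vartheta$. By $(R_2)$, we can remove from the necks boundedly many annuli of bounded modulus, so that on what remains no such distance lies in $[\vartheta/4,4\vartheta]$. On each remaining annulus or punctured disc, the groups of values within $\vartheta/4$ of one another are blocks. The map $\tilde g$ replaces each of them by its mean.

The rest of $\Sp$ can be divided into boundedly many cells, each contained in a disc $B_{r/2}(x)$. Over a cell we use the blocks \eqref{e:blocks} with $L_0=1$. Again $\tilde g$ takes a single value on each block.

We have thus divided $\Sp\setminus S$ into faces, with boundedly many edges and vertices. Over each face, take $q$ copies of the domain of every block of size $q$. Along an edge, the number of values shared by a block from one side and a block from the other is constant. Match that number of their copies. Matched copies carry the same value of $\tilde g$ along the edge. The result is a $Q$-sheeted covering of the complement of $S$ and the vertices, and $\tilde g$ lifts to it.

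Hence $\tilde g\in\mathscr B(C,C)$. For large $k$ this contradicts the choice of $g_k$. \qed

\part{Proof of the Descent Theorem}

\section{Maps with boundedly many branch points}

\begin{proposition}\label{p:finite}
For all $B$ and $K$ there are $s_0>0$ and a gauge $\Psi_0$ with the following property. From every $g\in\mathscr B(B,K)$ with $|F(g)|\le s_0$ there starts a path of duration at most $\frac12$ with
\[
\drop\ge\max\{2\mu\cost,\ \Psi_0(|F(g)|)\}.
\]
\end{proposition}

We use the structure $\R_{\rm an,exp}$ generated by the restricted analytic functions and the exponential. It is o-minimal \cite{DM}. Kurdyka's inequality \cite[Theorem 1]{Ku} gives the following. If $f$ is a definable $C^1$ function on a bounded open set, then there is a bounded, increasing, definable $C^1$ function $\psi$ on some interval $(0,s_0)$ such that
\[
\psi'(|f|)\,|\nabla f|\ge1\qquad\text{wherever }0<|f|<s_0 .
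\]

We note that $\Psi_1(s)=\min\{\psi'(s)^{-2},s\}$ dominates a gauge near $0$. Indeed, $\Psi_1^{-1/2}$ is integrable. By o-minimality, near $0$ the function $\Psi_1$ is $C^2$, it is convex or concave, and $\Psi_1/s^2$ is monotone. By integrability, $\Psi_1/s^2$ must be nonincreasing. If $\Psi_1$ is concave, it dominates $cs$. If it is convex, we continue it by a tangent line and multiply by a small constant. The same applies to the minimum of finitely many such functions.

\subsection{Charts}
Identify $\Sp$ with $\mathbb C\cup\{\infty\}$, and let $T_a(z)=(z+a)/(1-\bar az)$, which is a rotation. Consider a tree with root $o$ and $B$ leaves. To each vertex $c\ne o$ assign a point $y_c\in\mathbb C$. If $c$ is a leaf set $t_c=0$. Otherwise assign also $x_c\ne0$, and set
\[
L_c=x_c^{-2},\qquad t_c=e^{-L_c},\qquad\tau_c=t_c^{1/Q!}.
\]
Fix a rotation $U_o$ and a small $\delta_3>0$, and put $R_o=1$. For a child $c$ of $v$ define
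\[
U_c=U_v\circ T_{R_vy_c},\qquad R_c=\delta_3R_vt_c .
\]
The parameter $p=(x,y)$ determines the configuration of points $U_c(0)$, with $c$ a leaf. The sphere is divided into the \emph{necks} $U_c\{R_c<|z|<\delta_3R_v\}$ and the remaining \emph{bodies}, one for each vertex that is not a leaf.

A \emph{chart} is a small box of parameters about a base point $(0,y^0)$. Here siblings have distinct $y^0_c$, we have $|y_c^0|\le\frac14$ unless the parent is $o$, and $\delta_3$ is small depending on $y^0$ and $\lambda$.

Finitely many charts cover all configurations, however small their boxes are chosen. To see this, map configurations $(p_1,\dots,p_B)$ into a compact metric space by recording the positions, the directions of $p_i-p_j$, and the ratios $|p_i-p_j|/|p_i-p_l|\in[0,\infty]$. A point in the closure of the image determines a tree of collapsing groups and their limiting relative positions. For a nearby configuration, center each $U_c$ at a marked point of its group, and let $R_c$ be four times the diameter of the group in that coordinate. The resulting parameters tend to a base point $(0,y^0)$. Compactness now gives the claim.

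Each chart carries finitely many types of $Q$-sheeted covering. We fix a chart and a type.

\subsection{The energy in a chart}
In the coordinate $U_v^{-1}/R_v$, the hole of the body $v$ that belongs to the child $c$ is the image of $\{|\xi|\le\delta_3\}$ under
\[
m_c(\xi)=\frac{\xi+y_c}{1-R_v^2\bar y_c\xi}.
\]
Let $m_c^0$ be this map at the base point. We identify the body with the one at the base point by $\mathrm{id}+\sum_c\chi_c\,(m_c\circ(m_c^0)^{-1}-\mathrm{id})$, where the $\chi_c$ are fixed cutoffs around the holes. Let $\mathcal H$ be the Hilbert space of $\R^n$-valued $W^{1,2}$ functions on the coverings of the base bodies that have zero sum on each fiber.

Extend $\phi\in\mathcal H$ to the necks as the finite energy solution of $\Delta\Phi+\lambda\Phi=0$. This defines a map $g(p,\phi)\in\mathscr W$ and a quadratic form $f(p,\phi)=F(g(p,\phi))$ on $\mathcal H$.

\begin{lemma}\label{l:analytic}
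The form $f(p,\cdot)$ is a real-analytic function of the variables $(y_c,\tau_c,\tau_cL_c,1/L_c)$ near $(y^0,0,0,0)$, with values in the bounded forms on $\mathcal H$. Near the base point it is uniformly coercive on a fixed closed subspace of finite codimension.
\end{lemma}

\begin{proof}
The coefficients of the forms on the bodies are analytic in $y$ and $R_v$, and $R_v$ is a monomial in the $\tau_c$. It remains to treat a neck $\{r<|z|<R\}$. We write $t=r/R=e^{-L}$.

Its covering is a union of cyclic coverings, so we may expand in the modes $e^{\pm i\nu\theta}$ with $0\le\nu\in\frac1{Q!}\mathbb Z$. The radial equation is
\[
(\rho\partial_\rho)^2\Phi=\big(\nu^2-4\lambda\rho^2(1+\rho^2)^{-2}\big)\Phi .
\]
It has the solution $\rho^\nu\varphi(\rho)$ with $\varphi=\sum a_j\rho^{2j}$, where
\[
a_0=1,\qquad j(\nu+j)a_j=\lambda\sum_{i=1}^j(-1)^ii\,a_{j-i}.
\]
Thus $|a_j|\le(1+\lambda)^j$ for every $\nu$. It follows that $\varphi^{-2}=\sum c_j\rho^{2j}$ with $c_0=1$ and $|c_j|\le C^j$, uniformly in $\nu$.

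Let $A$ and $A'$ be the boundary values of a mode at $R$ and at $r$. By reduction of order, its energy is a constant multiple of
\[
\Big(\nu+\frac{R\varphi'(R)}{\varphi(R)}\Big)|A|^2-\Big(\nu+\frac{r\varphi'(r)}{\varphi(r)}\Big)|A'|^2+\frac1J\Big|\frac{t^\nu A}{\varphi(R)}-\frac{A'}{\varphi(r)}\Big|^2,
\]
where
\[
J=r^{2\nu}\int_r^R\frac{d\rho}{\rho^{1+2\nu}\varphi^2}=\sum_jc_jR^{2j}\,\frac{t^{2\nu}-t^{2j}}{2j-2\nu}.
\]
When $j=\nu$ the last fraction is to be read as $t^{2\nu}L$. For a leaf only the first term of the energy is present.

For $\nu>0$ the term $t^{2\nu}L$ is a monomial in $\tau$ and $\tau L$. Also $\nu/|j-\nu|\le1+Q!\,j$ for $j\ne\nu$. Since $R\le\delta_3$ is small, $2\nu J$ is holomorphic in $(R,\tau,\tau L)$ and within $\frac12$ of $1$ on a polydisc independent of $\nu$. For $\nu=0$ the difference $J-L$ is holomorphic in $(R,\tau)$, so $1/J$ is holomorphic in $(R,\tau,1/L)$.

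The energy of each mode is therefore a holomorphic form, bounded by $C(1+\nu)(|A|^2+|A'|^2)$. By the trace theorem, the sum of these forms is bounded and holomorphic on $\mathcal H$. At the base point the neck forms are bounded below by minus a multiple of the squared $L^2$ norms of the traces. The total form is thus a compact perturbation of a coercive one, and the last assertion follows.
\end{proof}

The variables in Lemma \ref{l:analytic} are smooth definable functions of $p$, also across $x_c=0$. Hence $f$ is smooth on the whole box.

\begin{lemma}\label{l:speed}
On bounded sets, the map $(p,\phi)\mapsto g(p,\phi)\in L^2(\Sp,\A_Q)$ is Lipschitz. It therefore extends to $x_c=0$, and the extension satisfies $F(g(p,\phi))\le f(p,\phi)$.
\end{lemma}

\begin{proof}
The map is even in each $x_c$. So it suffices to bound its derivative along segments on which all $x_c>0$ and $\phi$ is smooth. The rotations $U_c$ and the points of the bodies move with speed at most $C|\dot p|$. Since the Dirichlet energy is bounded, these motions contribute at most $C|\dot p|$. The change of $\phi$ contributes at most $C\|\dot\phi\|_{\mathcal H}$.

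It remains to bound the effect $\dot\Phi$ of moving the boundary circles of a neck. The function $\dot\Phi$ solves the same equation as $\Phi$. Its boundary values are $-\dot R\,\partial_\rho\Phi(R)$ and $-\dot r\,\partial_\rho\Phi(r)$. For each mode, the formula of reduction of order gives the following bounds.
\begin{itemize}
\item The solution with boundary values $1$ at $R$ and $0$ at $r$ is at most $C(\rho/R)^\nu$. Its $L^2$ norm is at most $CR(1+\nu)^{-1/2}$.
\item If $\nu>0$, the solution with boundary values $0$ at $R$ and $1$ at $r$ is at most $C(r/\rho)^\nu$. Its $L^2$ norm is at most $CR\tau(1+\nu)^{-1/2}$.
\item If $\nu=0$, the latter solution is at most $CL^{-1}\log(R/\rho)$. Its $L^2$ norm is at most $CR/L$.
\end{itemize}
On both circles $|\rho\partial_\rho\Phi|\le C(1+\nu)(|A|+|A'|)$. For $\nu=0$, on the inner circle, this improves to $CL^{-1}(|A|+|A'|)$. Summing over the modes,
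\[
\|\dot\Phi\|_{L^2}\le C\big(|\dot R|+R(\tau+L^{-2})|\dot r/r|\big)\|\phi\|_{\mathcal H}.
\]
Finally $|\dot r/r|\le|\dot R/R|+|\dot L|$, and $(\tau+L^{-2})|\dot L|\le C|\dot x|$ because $L=x^{-2}$. The last assertion of the lemma follows from lower semicontinuity.
\end{proof}

\subsection{Proof of Proposition \ref{p:finite}}
Let $g\in\mathscr B(B,K)$ with $|F(g)|\le1$. We may assume that its branch points have a parameter $p$ in the middle half of the box. Let $\phi\in\mathcal H$ be the restriction of the lift of $g$ to the bodies, so that $\|\phi\|_{\mathcal H}\le C$. On the covering we write $g=g(p,\phi)+\zeta$, where $\zeta$ is supported in the necks. Since the necks are small,
\[
F(g)=f(p,\phi)+F(\zeta),\qquad\|\zeta\|^2\le F(\zeta).
\]
Let $\mathsf N$ be the norm of the gradient of $f$ at $(p,\phi)$, with respect to both variables.

\medskip
{\bf Step 1: Gradient inequality.} Let $\mathcal H_1$ be the subspace in Lemma \ref{l:analytic}. For $e\in\mathcal H_1^\perp$ put $f_0(p,e)=\min_{e+\mathcal H_1}f(p,\cdot)$. This function is quadratic in the finite-dimensional variable $e$, and analytic in the variables of Lemma \ref{l:analytic}. It is therefore smooth and definable in $\R_{\rm an,exp}$.

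Let $e$ be the projection of $\phi$, and let $\phi^*$ be the minimizer. Coercivity gives $\|\phi-\phi^*\|_{\mathcal H}\le C\mathsf N$. Hence
\[
|\nabla f_0(p,e)|\le C\mathsf N,\qquad|F(g)-f_0(p,e)|\le F(\zeta)+C\mathsf N^2 .
\]
Either the last bound is at least $\frac12|F(g)|$, or $|f_0(p,e)|$ is comparable to $|F(g)|$ and we apply Kurdyka's inequality. Since there are finitely many charts and coverings, we obtain a single gauge $\Psi_2$ such that
\begin{equation}\label{e:kl}
F(\zeta)+\mathsf N^2\ge\Psi_2(|F(g)|)\qquad\text{whenever }|F(g)|\le s_0 .
\end{equation}

\medskip
{\bf Step 2: Paths.} We use two paths, both with $0\le t\le\frac14$.

The first is $g(p,\phi)+(1-\sigma t)\zeta$, with $0<\sigma\le4$. It has cost at most $C\sigma^2F(\zeta)$ and drop at least $\frac\sigma4F(\zeta)$.

The second is the image under $g(\cdot,\cdot)$ of the segment $(p,\phi)-\sigma t\nabla f$, with $\sigma$ small. The Hessian of $f$ is bounded. So by Lemma \ref{l:speed}, this path has cost at most $C\sigma^2\mathsf N^2$ and drop at least $\frac\sigma8\mathsf N^2$.

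Fix $\sigma$ small in terms of $\mu$. If $F(\zeta)\ge\sigma^2\mathsf N^2$, use the first path. Otherwise use the first path with $4$ in place of $\sigma$, followed by the second. In either case $\drop\ge2\mu\cost$ and $\drop\ge c(F(\zeta)+\mathsf N^2)$. Now apply \eqref{e:kl}. \qed

\section{Proof of Theorem \ref{t:descent}}

Let $B,K$ be as in Theorem \ref{t:branch}, and let $s_0\le1$ and $\Psi_0$ be as in Proposition \ref{p:finite}. Put $s=|F(g)|$.

If $s\ge s_0/2$, take $\gamma(t)=(1\mp\sigma t)g$ on $[0,1]$, with $\sigma=s_0/(2\mu)$ and the sign chosen so that $F$ decreases. The cost is at most $\sigma^2$ and the drop is at least $\sigma s$, which suffices. So assume $0<s<s_0/2$, and set
\[
\eps=c_0\Psi_0(s/2)\le c_0s,
\]
with $c_0$ small. It is enough to find a path of duration at most $3$ with $\drop\ge\mu\max\{\cost,\eps\}$.

Call a path of duration $\tau\le2$ a \emph{move} if $\drop\ge\mu(\cost+\tau\eps)$. We allow $\tau=0$. Starting from $g_0=g$, obtain $g_{j+1}$ from $g_j$ by a move whose drop is at least the smaller of $\mu\eps$ and half the supremum of all possible drops. If the total drop reaches $\mu\eps$ after finitely many steps, stop the first time it does so. The concatenation then has duration at most $3$, and we are done.

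Otherwise the drops tend to $0$, the total duration is at most $1$, and the total cost is at most $\eps$. So $g_j$ converges in $L^2$ to some $g^*\in\mathscr W$, with $\|g^*\|\le2$ and $F(g^*)\le\lim F(g_j)$. The tail of the concatenation is a move from $g_j$ to $g^*$.

If $F(g^*)<\lim F(g_j)$, the drops of these moves would be bounded away from zero. If $g^*$ were not $\eps$-stalled, the same would be true after appending a suitable path. Both cases contradict the choice of $g_{j+1}$. Hence $g^*$ satisfies Assumption \ref{a:stalled}, and $|F(g^*)-F(g)|\le\mu\eps$.

Theorem \ref{t:branch} joins $g^*$ to a map $\tilde g\in\mathscr B(B,K)$. For small $c_0$ we have $s/2\le|F(\tilde g)|\le2s$. Proposition \ref{p:finite} gives a path from $\tilde g$ with drop $\Delta\ge\Psi_0(s/2)$. The concatenation of these two paths has duration at most $1$, cost at most $2K\eps+\Delta/(2\mu)$, and drop at least $\Delta-K\eps$. Since $g^*$ is $\eps$-stalled, $\Delta\le C\eps=Cc_0\Psi_0(s/2)$. This is impossible for small $c_0$. \qed

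\part{Frequencies and Uniqueness of Tangent Functions}

\section{An inequality transversal to a spine}

Write $X=(x,y)\in\R^3\times\R^l$, with $l=m-3\ge0$. Fix a smooth nonincreasing function $\varphi$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Put $\phi(X)=\varphi(|X|)$ and
\begin{equation}\label{e:W}
W(u)=\int\phi|Du|^2+\alpha\int\frac{\varphi'(|X|)}{|X|}|u|^2=\int_{1/2}^1\frac{|\varphi'(\rho)|}{\rho}\big(I_{0,u}(\rho)-\alpha\big)\int_{\partial B_\rho}|u|^2\,d\rho .
\end{equation}

\begin{proposition}\label{p:cyl}
There is a gauge $\Psi$, depending only on $m,n,Q,\alpha$, such that every average-free Dir-minimizer $u$ on $B_6$ with $|u|\le1$ satisfies
\[
\Psi(|W(u)|)\le\mathcal D:=\int_{B_5}|x\cdot D_xu-\alpha u|^2+|D_yu|^2 .
\]
\end{proposition}

\begin{proof}
We may assume $|u|\le\frac14$. Let $r=|x|$ and $\xi=(r,y)$. Define $v(\xi)\in\mathscr W$, for a.e.\ $\xi$, by $u(r\theta,y)=r^\alpha v(\xi)(\theta)$. We abbreviate $F=F(v(\xi))$ and set
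\[
\mathcal L=r^{2\alpha+2}\|\nabla_\xi v\|^2+r^{2\alpha}F .
\]
A direct computation gives
\[
r^2\int_\Sp|Du|^2=\mathcal L+\alpha\,\partial_r\big(r^{2\alpha+1}\|v\|^2\big).
\]
Hence $W(u)=\int\phi\mathcal L\,d\xi$, and $v$ minimizes $\int\mathcal L\,d\xi$ under compactly supported changes in $\{r>0\}$. In these coordinates the integrand of $\mathcal D$ is $r^{2\alpha+2}(r^2\|v_r\|^2+\|\nabla_yv\|^2)$.

The inner variation along a vector field $Y(\xi)$ reads
\begin{equation}\label{e:inner}
\int F\operatorname{div}(r^{2\alpha}Y)+\|\nabla v\|^2\operatorname{div}(r^{2\alpha+2}Y)-2r^{2\alpha+2}\,\partial_aY^b\langle v_a,v_b\rangle\,d\xi=0 .
\end{equation}
By a cutoff argument, it also holds for Lipschitz fields $Y=\zeta\partial_r$ with bounded support and $|\zeta|\le Cr$.

\medskip
{\bf Step 1: $W(u)$ is an average of $F$.} Take $Y=r\phi\,\partial_r$, as in \cite{S93}. Since $|\phi_r|\le Cr$, we get
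\[
(2\alpha+1)W(u)=-\int r^{2\alpha+1}\phi_r\,F\,d\xi+O(\mathcal D).
\]
Let $\chi_1\in C_c^\infty(2,3)$ be nonnegative with integral $1$, and set
\[
\chi(r,y)=-\chi_1(r)\int_0^\infty\rho^{2\alpha+1}\phi_r(\rho,y)\,d\rho,\qquad\zeta=r^{-2\alpha}\int_0^r\big(\rho^{2\alpha+1}\phi_r+\chi\big)\,d\rho .
\]
Then $\chi\ge0$, the function $\zeta$ vanishes for $r\ge3$, and $|\zeta|+|\nabla_y\zeta|+r|\zeta_r|\le Cr^3$. Using $Y=\zeta\partial_r$ in \eqref{e:inner}, we obtain
\begin{equation}\label{e:avg}
(2\alpha+1)W(u)=\int F\chi\,d\xi+O(\mathcal D).
\end{equation}

\medskip
{\bf Step 2: Freezing a slice.} Let $\Pi:\R^{l+1}\to\R^{l+1}$ be smooth, with $|\Pi(e)|\le|e|$, $\Pi(e)=0$ for $|e|\le\frac12$, and $\Pi(e)=e$ for $|e|\ge1$. For $\xi_0\in\operatorname{spt}\chi$ put
\[
v^{\xi_0}(\xi_0+e)=v(\xi_0+\Pi(e)).
\]
By Fubini's theorem this is an admissible competitor for a.e.\ $\xi_0$. Let $\mathsf X(\xi_0)\ge0$ be the amount by which it increases $\int\mathcal L$. We claim that
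\begin{equation}\label{e:freeze}
\int\mathsf X\chi\,d\xi_0\le C\mathcal D .
\end{equation}
Fix $e$ with $|e|<1$ and integrate in $\xi_0$ first. The gradient terms contribute $O(\mathcal D)$. With $\chi_e(\xi)=\chi(\xi)\,r(\xi+e)^{2\alpha}$, the remaining terms contribute
\[
\int F(v(\xi))\big(\chi_e(\xi-\Pi(e))-\chi_e(\xi-e)\big)\,d\xi .
\]
The bracket is the divergence of the field $(e-\Pi(e))\int_0^1\chi_e(\xi-e+t(e-\Pi(e)))\,dt$. This field is bounded in $C^1$ and supported in $\{1<r<4,\ |y|\le2\}$. By \eqref{e:inner} the integral is $O(\mathcal D)$, which proves \eqref{e:freeze}.

\medskip
{\bf Step 3: Inserting a path.} We have $\|v(\xi_0)\|\le1$. Let $\gamma$ be the path from $v(\xi_0)$ given by Theorem \ref{t:descent}, extended as a constant to $[0,\infty)$. On $\{|e|\le\frac12\}$ replace $v^{\xi_0}$ by $\gamma(6-12|e|)$.

This raises $\int\mathcal L$ by at most $C\cost(\gamma)$ on $\{\frac14<|e|<\frac12\}$, and lowers it by at least $c\drop(\gamma)$ on $\{|e|\le\frac14\}$. The constants depend only on $m$ and $\alpha$. We choose $\mu=2C/c$. Minimality then gives
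\[
\Psi(|F(v(\xi_0))|)\le\drop(\gamma)\le C\,\mathsf X(\xi_0).
\]
Integrate against $\chi$ and use Jensen's inequality, \eqref{e:freeze} and \eqref{e:avg}. Since $\Psi(s)\le s$ and $\Psi(Cs)\le C^2\Psi(s)$, we get $\Psi(|W(u)|)\le C\mathcal D$. Replacing $\Psi$ by $\Psi/C$ completes the proof.
\end{proof}

\section{Frequencies and uniqueness}

\subsection{Proof of Theorem \ref{t:gap}}
By the H\"older estimate \cite[Theorem 3.9]{DS}, the set $\mathscr F(Q,n)$ is bounded away from $0$. Suppose that it accumulates at some $\alpha>0$. A homogeneous Dir-minimizer $u$ of non-integer degree $\alpha'$ is average-free. Normalize it so that $\sup_{B_6}|u|=1$. For $\alpha'$ near $\alpha$ we then have $|W(u)|\ge c|\alpha'-\alpha|$ and $\mathcal D\le C|\alpha'-\alpha|^2$. Proposition \ref{p:cyl}, with $m=3$, gives
\[
\Psi(|\alpha'-\alpha|)\le C|\alpha'-\alpha|^2 .
\]
As $\alpha'\to\alpha$, this contradicts $s^2=o(\Psi(s))$. \qed

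\subsection{Proof of Theorem \ref{t:main}}
A tangent function that is invariant along an $(m-3)$-dimensional subspace restricts to a Dir-minimizer on $\R^3$. So if $I_{p,u}(0)\notin\mathscr F(Q,n)$, no tangent function at $p$ has this invariance. By Almgren's stratification (see \cite{FMS}), such points form a set of dimension at most $m-4$, and there are none if $m=3$.

The set $\mathscr F(Q,n)$ is countable. We may therefore fix $\alpha$ and study the Borel set $E_\alpha$ of points of $\Delta_Q$ with frequency $\alpha$ at which the conclusion fails.

Suppose that $l=m-3\ge1$ and $\dim E_\alpha>l-1$. Frostman's lemma \cite[Theorem 8.8]{Mat} gives a probability measure $\mathfrak m$, supported on a compact set $\mathsf K\subset E_\alpha$, with $\mathfrak m(B_r)\le Cr^s$ for some $s>l-1$. If $l=0$ and $E_\alpha\ne\emptyset$, let $\mathfrak m$ be a Dirac mass at a point of $E_\alpha$. We will show that the conclusion of the theorem holds $\mathfrak m$-a.e., which is a contradiction.

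Put $C_0=6+\sqrt m$. After restricting and rescaling, we may assume that $\mathsf K$ lies in a unit cube, at distance more than $4C_0$ from $\partial\Omega$. Take an integer $M\ge2C_0$ for which Lemma \ref{l:spread} holds, and let $r_j=M^{-j}$. Let $G_j$ be the union of the spread cubes of side $r_j$, in the sense of that lemma. If $l=0$, all cubes count as spread. For $p\in\mathsf K$ set
\[
e(p,r)=I_{p,u}(r)-\alpha,\qquad e_j(p)=e(p,C_0r_j),\qquad d_j=\sum_{i\ge j}2^{j-i}(e_i-e_{i+1}).
\]
By Dini's theorem, $e_j\downarrow0$ uniformly on $\mathsf K$. Moreover $\sum_{j\ge J}d_j\le2e_J$.

\medskip
{\bf Step 1: One scale.} Let $z_p=(X-p)\cdot Du-\alpha u$. The monotonicity formula for the frequency can be written as
\begin{equation}\label{e:mono}
\int_{\partial B_r(p)}|z_p|^2=\big(\tfrac12r\partial_re+e^2\big)\int_{\partial B_r(p)}|u|^2 .
\end{equation}
Integrating in $r$ gives
\[
\int_{B_{C_0r_j}(p)}|z_p|^2\le C\,q_j(p)\,r_j^m\sup_{B_{C_0r_j}(p)}|u|^2,\qquad q_j:=d_j+e_j^2 .
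\]

Let $\mathsf Q$ be a spread cube of side $r_j$ and positive measure, and let $p_0\in\mathsf Q\cap\mathsf K$. Denote by $\langle q_j\rangle_{\mathsf Q}$ the $\mathfrak m$-average of $q_j$ over $\mathsf Q$. We can choose successively $p_1,\dots,p_l\in\mathsf Q\cap\mathsf K$, each at distance at least $r_j/M$ from the affine span of the previous points, and with $q_j(p_i)\le M^m\langle q_j\rangle_{\mathsf Q}$.

Take $p_0$ as the origin and the span of the $p_i$ as $\R^l$. Then
\[
p_i\cdot Du=z_{p_0}-z_{p_i},\qquad x\cdot D_xu-\alpha u=z_{p_0}-y\cdot D_yu .
\]
These identities bound the integrand of $\mathcal D$, at scale $r_j$, by $C\sum_i|z_{p_i}|^2$. Since the frequency is bounded, $\sup_{B_{2C_0r_j}}|u|^2$ is comparable to the mean of $|u|^2$ over $\partial B_{r_j/2}$. Apply Proposition \ref{p:cyl} to the normalized map $u(r_j\,\cdot)$ and use \eqref{e:W}. We get
\[
\Psi(e_{j+1}(p_0))\le C\big(q_j(p_0)+\langle q_j\rangle_{\mathsf Q}\big).
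\]
Now integrate over $G_j$. We have $e_j^2\le2e_{j+1}^2+Cd_j$, and $e_{j+1}^2=o(\Psi(e_{j+1}))$ uniformly on $\mathsf K$. For large $j$ we conclude that
\begin{equation}\label{e:onescale}
\int_{G_j}\Psi(e_{j+1})\,d\mathfrak m\le C\int d_j\,d\mathfrak m .
\end{equation}

\medskip
{\bf Step 2: Summation.} By Lemma \ref{l:spread} there is an integer $P\ge2$ with the following property. Outside a set of measure $C2^{-PJ}$, each point lies in at least $J$ of the sets $G_j$ with $J\le j<PJ$.

Let $J_i=P^i$ and $a_i=\int e_{J_i}\,d\mathfrak m$. Sum \eqref{e:onescale} over $J_i\le j<J_{i+1}$ and apply Jensen's inequality. For large $i$,
\[
J_i\,\Psi(a_{i+1})\le C\big(a_i+2^{-J_i}\big).
\]
Put $b_i=J_ia_i$ and $\varrho(t)=t/\sqrt{\Psi(t)}$. The function $\varrho$ is nondecreasing, and $\int_0^1\varrho(t)\,dt/t<\infty$. The last inequality gives $b_{i+1}^2\le C\varrho(a_{i+1})^2(b_i+2^{-i})$. By Young's inequality,
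\[
\sqrt{b_{i+1}}\le\tfrac12\sqrt{b_i}+2^{-i/2}+C\varrho(a_{i+1}).
\]
It follows first that $b_i$ is bounded, so $a_i\le CP^{-i}$. Then $\sum\varrho(a_i)<\infty$, and the same inequality gives $\sum\sqrt{b_i}<\infty$. Therefore
\begin{equation}\label{e:sum}
\sum_i\sqrt{J_i\,e_{J_i}(p)}<\infty\qquad\text{for $\mathfrak m$-a.e.\ }p .
\end{equation}

\medskip
{\bf Step 3: Convergence.} Fix $p$ as in \eqref{e:sum}. Let $\hat u_r$ be the trace of $u(p+r\,\cdot)$ on $\partial B_1$, normalized in $L^2$. By \eqref{e:mono}, $\|r\partial_r\hat u_r\|_{L^2}^2=\frac12r\partial_re$. Apply the Cauchy--Schwarz inequality on each interval $[C_0r_{J_{i+1}},C_0r_{J_i}]$. By \eqref{e:sum}, the curve $r\mapsto\hat u_r$ has finite length, so it converges as $r\downarrow0$.

Moreover $\int_0^1e(p,r)\,dr/r\le C+C\sum_iJ_ie_{J_i}(p)<\infty$. The logarithm of $r^{1-m-2\alpha}\int_{\partial B_r(p)}|u|^2$ has derivative $2e/r$, so this quantity has a finite positive limit.

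The maps $r^{-\alpha}u(p+r\,\cdot)$ are precompact for locally uniform convergence, and their limits are $\alpha$-homogeneous Dir-minimizers \cite[Theorem 3.19]{DS}. We have shown that all these limits have the same nonzero trace on $\partial B_1$. This completes the proof. \qed

\appendix

\section{Two combinatorial lemmas}

\begin{lemma}\label{l:chain}
Let $S_k\subset\Sp$ be finite sets with $\#S_k\to\infty$, and let $M\in\mathbb N$. There are points $z_k,x_k^1,\dots,x_k^M\in S_k$ with
\[
1\gg|x_k^1-z_k|\gg\dots\gg|x_k^M-z_k|>0 .
\]
\end{lemma}

\begin{proof}
Let $\delta_k\to0$ slowly, and put $S^0=S_k$. By the pigeonhole principle, there is $S^{i+1}\subset S^i$ with $\diam S^{i+1}\le\delta_k\diam S^i$ and $\#S^{i+1}\ge c\delta_k^2\,\#S^i$. If $\delta_k$ decreases slowly enough, then $\#S^M\ge2$. Take $z_k\in S^M$, and take $x_k^i\in S^i$ at distance at least $\frac12\diam S^i$ from $z_k$.
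\end{proof}

\begin{lemma}\label{l:spread}
Let $l\ge1$. Let $\mathfrak m$ be a probability measure on a unit cube of $\R^m$, with $\mathfrak m(B_r)\le Cr^s$ for all balls, where $s>l-1$. Call an $M$-adic cube $\mathsf Q$ of side $r$ \emph{spread} if, for every affine $(l-1)$-plane $V$,
\[
\mathfrak m\{X\in\mathsf Q:\dist(X,V)\ge r/M\}\ge M^{-m}\,\mathfrak m(\mathsf Q).
\]
Let $N_J(X)$ be the number of spread cubes containing $X$ in the first $J$ generations. There is $c>0$ such that, for every sufficiently large $M$, we have $\mathfrak m\{N_J\le cJ\}\le C2^{-J}$ for all $J$.
\end{lemma}

\begin{proof}
For any cube $\mathsf Q$, the sum of $\mathfrak m^{1/2}$ over its children is at most $M^{m/2}\mathfrak m(\mathsf Q)^{1/2}$. If $\mathsf Q$ is not spread, then all but $C_mM^{l-1}$ of its children have total mass at most $M^{-m}\mathfrak m(\mathsf Q)$. In that case the sum is at most $C_mM^{(l-1)/2}\mathfrak m(\mathsf Q)^{1/2}$. By induction, the cubes of generation $J$ satisfy
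\[
\sum_{\mathsf Q}\mathfrak m(\mathsf Q)^{1/2}M^{-mN_J(\mathsf Q)/2}\le\big(C_mM^{(l-1)/2}\big)^J .
\]
Since $\mathfrak m(\mathsf Q)^{1/2}\le CM^{-sJ/2}$, it follows that
\[
\mathfrak m\{N_J\le cJ\}\le C\big(C_mM^{(l-1-s+mc)/2}\big)^J .
\]
Take $c=(s-l+1)/(2m)$, and then take $M$ large.
\end{proof}

\end{document}
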